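\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\LL{\mathcal L}
\def\GG{\mathcal G}

\begin{document}

\title[Energy exchange and recollisions for the ball--piston gas]{Energy exchange and recollision clusters for the ball--piston gas in the rare interaction limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider finitely many point particles, each in its own planar dispersing billiard, and pistons which move freely on intervals and enter corners of the billiards to a depth $\delta$. For absolutely continuous initial laws we prove that, as $\delta\to0$, the kinetic energies on the time scale $\delta^{-2}$ converge in finite-dimensional distributions to a Markov jump process. For one ball and one piston this is the limit predicted by B\'alint, Gilbert, N\'andori, Sz\'asz and T\'oth. We also determine when the limit is given by single collisions. If the axis of a piston does not point into its corner, then collisions occur in clusters, the extremal index is less than one, and a jump of the limit process is the outcome of a whole cluster.
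\end{abstract}

\maketitle

\section{Introduction}

Suppose a point particle, the \emph{ball}, moves in a planar cell with dispersing walls, and a flat \emph{piston} moves back and forth on an interval. Let the interval reach a distance $\delta$ into a corner of the cell. The two bodies collide only if both are at the corner at once, which happens about once in time $\delta^{-2}$. Between these collisions each body keeps its energy. B\'alint, Gilbert, N\'andori, Sz\'asz and T\'oth \cite{BGNST} introduced this Hamiltonian system as a building block for a model of heat conduction. They argued heuristically and numerically that its energies converge to a Markov jump process as $\delta\to0$.

There are three difficulties in proving this. The piston is integrable, so it does not forget its phase between collisions. The ball must meet the piston within a time window of length $\delta$, while the standard mixing estimates for cells with corners concern the billiard map, which does not see time. Finally, the Markov property requires control of the system conditioned on all its earlier collisions.

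In this paper we prove the convergence for every finite network of balls and pistons, with arbitrary piston masses. We also allow a piston to be tilted with respect to its corner. This can change the limit process.

\subsection{Background on rare interaction limits}

Gaspard and Gilbert \cite{GG} proposed to derive Fourier's law for the confined hard discs of \cite{BLPS} in two steps. The first is a rare interaction limit, leading to a jump process for the energies. The second is a hydrodynamic limit for that process. Spectral gaps for such processes are studied in \cite{GKS,Sasada}. The ball--piston gas was proposed as a test case for the first step.

The closest rigorous results that we know are the following. Dolgopyat and N\'andori \cite{DN} obtained an exponential law for the \emph{first} collision of two small discs in a Sinai billiard. B\'alint, N\'andori, Sz\'asz and T\'oth \cite{BNST} proved equidistribution of standard pairs for dispersing billiard flows without corners, a tool intended for this programme. Dolgopyat and Liverani \cite{DL} treated weak smooth coupling of geodesic flows, where the limit is a diffusion.

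Our only statistical input is decay of correlations for the billiard map of a single cell \cite{Ch,DT}. We handle the conditioning on the past by a shadowing argument which also controls measure. It rests on the classical monotonicity of a quadratic form along semi-dispersing billiard orbits, see \cite{LW}. We handle the phase of the piston by averaging over its speed. Averaging over speeds is also used in \cite{DN}.

\subsection{Clusters and the extremal index}

Collisions are visits of the flow to a shrinking piece of a hypersurface. Such visits may come in clusters, and the reciprocal of the mean cluster size is the \emph{extremal index} \cite{Lead}. The formal derivation of the jump process computes its rates from the equilibrium flux through the hypersurface. This presumes that the index is one. We give a geometric criterion for this to hold. In general we count each cluster once by means of a distinguished member, as is usual in extreme value theory \cite{OB}.

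\subsection{Organization of the paper}

Section \ref{sec.statement} defines the gas and the limit process and states the two theorems. In Section \ref{sec.proof} we reduce the convergence to three conditions and check each of them. Section \ref{sec.discussion} describes what the method leaves open.

\section{Statement of Results}\label{sec.statement}

\subsection{The ball--piston gas}

A \emph{cell} is a compact connected domain $Q\subset\R^2$ bounded by finitely many $C^\infty$ dispersing arcs of nonzero curvature. Arcs meet in pairs at corners, with interior angles in $(0,\pi)$. The area of $Q$ is $|Q|$.

There are finitely many balls $b$ and pistons $p$. Ball $b$ has mass one and position $q_b$ in a cell $Q_b$. Piston $p$ has mass $M_p>0$ and position $z_p\in[-\delta,\ell_p+\delta]$, where $\ell_p>0$. A \emph{link} $j$ consists of a ball $b$, a corner $o$ of $Q_b$, one end of the interval of a piston $p$, and a unit vector $e$ such that, for some $c>0$,
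\[
e\cdot(q-o)\le-c|q-o|\qquad\text{for all }q\in Q_b .
\]
Each corner, each end and each pair $(b,p)$ occurs in at most one link. Put $z^j=z_p$ if the link uses the left end and $z^j=\ell_p-z_p$ if it uses the right end. The link imposes the constraint
\begin{equation}\label{eq.constraint}
e\cdot(q_b-o)\le z^j .
\end{equation}
The bodies move freely and reflect elastically at their walls. When equality holds in \eqref{eq.constraint}, the ball and piston collide elastically along the direction $e$. We call this a \emph{contact}. At a contact $|q_b-o|=O(\delta)$ and $-\delta\le z^j\le 0$.

Let $D_\delta\subset\R^d$ be the configuration space. In the coordinates $q_b,\sqrt{M_p}\,z_p$ the motion is a semi-dispersing billiard flow $\Phi_t$ on $D_\delta\times\R^d$. It preserves Lebesgue measure $m$, which we normalize by giving $D_0$ volume one. Note that $D_0$ is the product of the cells and the intervals $[0,\ell_p]$, and that $D_0\subset D_\delta$. Let $E(x)$ be the vector of kinetic energies of the bodies in the state $x$.

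The model of \cite{BGNST} has one ball and one piston of equal mass. Its cell is the diamond between four equal overlapping discs centred at the vertices of a square, and $-e$ bisects the corner.

\subsection{The limit process}

Fix a link $j$. Let $V$ be the closed tangent wedge of $Q_b$ at $o$. Rescale by $y=(q_b-o)/\delta$ and $\zeta=z^j/\delta$, and divide time by $\delta$. In the limit we obtain the \emph{corner billiard} in the polyhedron
\[
\{(y,\zeta):\ y\in V,\quad \zeta\ge-1,\quad e\cdot y\le\zeta\}.
\]
Write $v=\dot y$ and $u=\dot\zeta$. The contact face is parametrized by the triangle
\[
\Delta_j=\{y\in V:\ e\cdot y\ge-1\}.
\]

A \emph{contact state} $\omega$ consists of a link $j$, a point $y$ in the interior of $\Delta_j$, incoming velocities with $e\cdot v>u$, and the energies of the other bodies. On the space $\Omega$ of contact states put
\[
d\nu=\frac{e\cdot v-u}{|Q_b|\,\ell_p}\,dy\,dw ,
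\]
where $dw$ is the image of Lebesgue measure on the velocities of all the bodies. The part $\Omega_R$ of total energy at most $R$ has finite measure.

We call $\omega$ \emph{regular} if its orbit in the corner billiard exists for all positive and negative times, has finitely many reflections, avoids the edges, and never moves parallel to a face. A regular state is \emph{leading} if there is no earlier contact on this orbit. For a leading state let $n(\omega)$ be the number of contacts on the orbit, and $E^+(\omega)$ the vector of energies after the last one.

\begin{lemma}\label{lem.corner}
The regular states form an open set of full $\nu$-measure, on which the sequence of reflections is locally constant. Moreover
\begin{equation}\label{eq.kac}
\int_{\{\omega\in\Omega_R\ \mathrm{leading}\}}n\,d\nu=\nu(\Omega_R).
\end{equation}
\end{lemma}

For a function $h$ on $\Omega$ and a vector of energies $E$ define
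\[
\bar h(E)=\sum_j\frac1{|Q_b|\,\ell_p}\int_{\Delta_j}\int_0^{2\pi}\frac12\sum_{u=\pm\sqrt{2E_p/M_p}}(e\cdot v-u)_+\,h(\omega)\,\frac{d\vartheta}{2\pi}\,dy ,
\]
where $v=\sqrt{2E_b}(\cos\vartheta,\sin\vartheta)$. For a function $g$ of the energies put $h_g(\omega)=g(E^+(\omega))-g(E(\omega))$ if $\omega$ is leading, and $h_g(\omega)=0$ otherwise. Then
\[
\LL g=\overline{h_g}
\]
is the generator of a jump process which conserves the total energy. Its rates are bounded when the total energy is bounded.

\begin{theorem}\label{thm.main}
Let $x$ have any absolutely continuous law on $D_0\times\R^d$. As $\delta\to0$, the finite-dimensional distributions of
\[
\big(E(\Phi_{t/\delta^2}x)\big)_{t\ge0}
\]
converge to those of the Markov process with generator $\LL$ and initial value $E(x)$.
\end{theorem}

\begin{remark}
The initial law need not be close to equilibrium. It may be concentrated in an arbitrarily small open set. We do not treat initial laws under which each individual energy has an exactly prescribed value.
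\end{remark}

\subsection{Aligned and tilted pistons}

Define the extremal index $\theta_j$ as the $\nu$-proportion of leading states among the states of link $j$ in $\Omega_R$. By scaling it does not depend on $R$. The identity \eqref{eq.kac} holds for each link separately, so $1/\theta_j$ is the mean number of contacts in a cluster.

\begin{theorem}\label{thm.index}
For every link $j$ and every piston mass the following hold.
\begin{enumerate}
\item If $-e\in V$, then $\theta_j=1$ and every jump at this link is a single elastic collision. If also $M_p=1$, then the pair $(E_b,E_p)$ jumps to $(E_b+E_p-s,s)$ at rate
\[
\frac{|\Delta_j|}{\pi|Q_b|\,\ell_p}\sqrt{\frac{\max(s,E_p)}{2s(E_b-s)}}\;ds,\qquad 0<s<E_b .
\]
\item If $-e\notin V$, then $\theta_j<1$.
\end{enumerate}
\end{theorem}

\begin{remark}
The model of \cite{BGNST} belongs to case (1). Case (2) occurs in the same diamond if we turn the piston by an angle strictly between half the corner angle and $\pi/4$.
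\end{remark}

\section{Scheme of proof}\label{sec.proof}

We divide time into windows of length
\[
L=\delta^{-3/2}.
\]
In one window a ball typically visits a corner many times, but the mean number of contacts is of order $L\delta^2=\delta^{1/2}$. We write $A\lesssim B$ for $A\le CB$ with $C$ independent of $\delta$. Functions on a phase space are extended by zero outside it, and $\|\cdot\|_1$ is the norm of $L^1(m)$.

The \emph{free flow} is obtained by dropping the constraints \eqref{eq.constraint}. This enlarges the configuration space by a set of volume $O(\delta^3)$. A \emph{crossing} is a passage of the free flow through a contact face with $e\cdot v>u$. The free and true orbits agree up to the first contact.

The \emph{rate} of a class of contacts or crossings is the $m$-integral of their number per unit time. It equals the flux of $m$ through the corresponding set of states. The rescaled contact faces converge to the triangles $\Delta_j$. Hence, for both flows and uniformly in $W\subset\Omega_R$,
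\begin{equation}\label{eq.flux}
\text{the rate of the states in $W$ is }\ \delta^2(\nu(W)+o(1)).
\end{equation}
The total rate at energy at most $R$ is $\delta^2(\nu(\Omega_R)+o(1))$.

Let $\Omega^*$ be the open set of leading states with all energies positive. For $h\in C_c(\Omega^*)$ let $H_h(x)$ be the sum of $h$ over the crossings of the free orbit of $x$ during $[0,L]$. Fix a smooth compactly supported function $g$ of the energies and put
\[
G=g\circ E\circ\Phi_L-g\circ E .
\]
Let $J$ be a product, over the bodies, of standard even mollifiers in position and velocity. Its radius is a fixed large power of $\delta$, chosen in Section \ref{sec.S}. We test against functions of the past of the form
\begin{equation}\label{eq.past}
F(x)=\rho(x)\prod_{i=1}^k g_i\big(E(\Phi_{t_i/\delta^2}x)\big),\qquad 0=t_0\le t_1\le\dots\le t_k,
\end{equation}
where $\rho$ and the $g_i$ are smooth and compactly supported. We will check three conditions.

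\medskip
\noindent\textbf{Condition S (stability).} For each $t$, uniformly for $t_k\le\delta^2s\le t$,
\[
\int F\cdot(G-G*J)\circ\Phi_s\,dm=o(L\delta^2).
\]

\noindent\textbf{Condition C (clusters).} For every $\varepsilon>0$ there is $h\in C_c(\Omega^*)$ such that $\|h-h_g\|_{L^1(\nu)}\le\varepsilon$ and, for all small $\delta$,
\[
\|G-H_h\|_1\le\varepsilon L\delta^2 .
\]

\noindent\textbf{Condition A (averaging).} For every $h\in C_c(\Omega^*)$,
\[
\|H_h*J-L\delta^2\,\bar h\circ E\|_1=o(L\delta^2).
\]

Only the first condition involves the past. The other two concern a single window in equilibrium.

\subsection{Proof of Theorem \ref{thm.main}}

Assume the three conditions. By approximation in total variation we may suppose that the initial density $\rho$ is smooth, with compact support in the interior of $D_0\times\R^d$.

Convolution with $J$ contracts $L^1$, and $\|\bar h\circ E\|_1\lesssim\|h\|_{L^1(\nu)}$. So Conditions C and A give
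\[
\|G*J-L\delta^2(\LL g)\circ E\|_1=o(L\delta^2).
\]
Since $F$ is bounded and $m$ is invariant, Condition S now gives
\begin{equation}\label{eq.window}
\int F\cdot G\circ\Phi_s\,dm=L\delta^2\int F\cdot(\LL g)\circ E\circ\Phi_s\,dm+o(L\delta^2).
\end{equation}

Define signed measures $m_t^\delta$ by $m^\delta_t(f)=\int F\cdot f\circ E\circ\Phi_{t/\delta^2}\,dm$. Energies change only at contacts, so by \eqref{eq.flux}
\begin{equation}\label{eq.equi}
|m^\delta_t(f)-m^\delta_{t'}(f)|\lesssim|t-t'|\,\|f\|_\infty .
\end{equation}
Sum \eqref{eq.window} over the $O(1/(L\delta^2))$ windows between $t_k/\delta^2$ and $t/\delta^2$. Use \eqref{eq.equi} for the last incomplete window and for the Riemann sum. We obtain
\begin{equation}\label{eq.forward}
m^\delta_t(g)=m^\delta_{t_k}(g)+\int_{t_k}^tm^\delta_{t'}(\LL g)\,dt'+o(1).
\end{equation}

By invariance of $m$, the $m_t^\delta$ have uniformly bounded densities with respect to one finite measure $\pi_0$, the image under $E$ of Lebesgue measure on a large ball of velocities. By \eqref{eq.equi}, every sequence $\delta\to0$ has a subsequence along which these densities converge weak-$*$ in $L^\infty(\pi_0)$ for all $t$. The limits $m_t$ satisfy \eqref{eq.forward} without the error term. Since $g$ is arbitrary, this is an identity between measures. The rates are bounded, so its only solution is $m_t=m_{t_k}e^{(t-t_k)\LL}$.

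For $k=0$ the measure $m_{t_k}$ is the law of $E(x)$. For $k\ge1$ it is determined by the limiting distribution at the $k$ times $t_1,\dots,t_k$. Induction on $k$ proves the theorem. \qed

\subsection{Checking condition S}\label{sec.S}

We show that a very small displacement in the middle of a long orbit can be compensated by a change of the initial state which almost preserves measure. In this subsection $D$ is either $D_\delta$ or a single cell, $\Phi$ is its billiard flow, and a state is written $x=(q,w)$.

\begin{proposition}\label{prop.shadow}
Fix $k$ and $R$. There is $K_0$ such that the following holds for all small $\tau>0$, uniformly in $\delta$. Let
\[
0\le r_1\le\dots\le r_k\le s\le s+r\le\tau^{-1/4}.
\]
Let $f$ and $\gamma$ be bounded by $1$ and $\tau^{-1}$-Lipschitz. Suppose $F(x)=f(\Phi_{r_1}x,\dots,\Phi_{r_k}x)$ vanishes for $|w|>R$. Then for every $\xi\in\R^{2d}$ with $|\xi|\le\tau^{K_0}$,
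\[
\int F(x)\,\big[(\gamma\circ\Phi_r)(\Phi_sx+\xi)-(\gamma\circ\Phi_r)(\Phi_sx)\big]\,dm(x)=O(\tau^{1/4}).
\]
\end{proposition}

Condition S follows. Take $\tau=\delta^{40}$ and let $J$ be supported in $\{|\xi|\le\tau^{K_0}\}$. Apply the proposition to a multiple of $g\circ E$, with $r=L$ and with $r=0$, and average over $\xi$. The error is $O(\delta^{10})$.

\begin{proof}
Below, $C$ denotes constants independent of $\tau,\delta$ and $K_0$. Choose times $s_i=s_0+i\tau$, $0\le i\le n$, with $s_0<0$, $s_n>s+r$ and $n=O(\tau^{-5/4})$, so that $s$ is one of them. By invariance of $m$ we may label orbits by their state at time $s_0$.

\smallskip
\noindent\textbf{Good orbits.} Call a state with $|w|<R+1$ \emph{bad} if one of the following holds, where ``near'' means within distance $10(R+1)\tau$:
\begin{itemize}
\item $q$ is near two faces of $\partial D$;
\item $q$ is near a face and the component of $w$ normal to it has modulus at most $\sqrt\tau$;
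\item $q$ is within $\tau^2$ of $\partial D$.
\end{itemize}
Any two faces are either a fixed distance apart or uniformly transversal. So the bad states have measure $O(\tau^{3/2})$. Call an orbit with $|w|<R+1$ \emph{good} if none of its states $X_i$ at the times $s_i$ is bad, and it is farther than $\tau^2$ from $\partial D$ at the times $r_1,\dots,r_k,s+r$. The other orbits with $|w|<R+1$ have measure $O(\tau^{1/4})$.

During one step of a good orbit at most one face is within reach. If there is one, the normal velocity stays at least $\sqrt\tau/2$ in modulus. So the step has at most one reflection, and it occurs after a time at least $\tau^2/(R+1)$. By the implicit function theorem, $\Phi_\tau$ is smooth on the ball of radius $\tau^5$ about $X_i$, with first and second derivatives bounded by $\tau^{-C}$. The same holds for the partial steps ending at $r_1,\dots,r_k,s+r$.

On sequences $X=(X_0,\dots,X_n)$, $X_i=(q_i,w_i)$, near a good orbit define
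\[
\Xi(X)=\big(q_0,\ q_n,\ (X_{i+1}-\Phi_\tau X_i)_{0\le i<n}\big).
\]
Its domain and range have the same dimension. We use the maximum norm over $i$.

\smallskip
\noindent\textbf{The linear estimate.} We claim that at a good orbit
\begin{equation}\label{eq.inverse}
\|(D\Xi)^{-1}\|\le\tau^{-C}.
\end{equation}
For a tangent vector $Y=(q',w')$ put $\mathcal Q(Y)=q'\cdot w'$. In free flight $\frac d{dt}\mathcal Q=|w'|^2$. Consider a reflection with incoming velocity $w$, inward normal $N$ and reflection matrix $\mathsf R$. The point of reflection varies by $q''=q'-\frac{q'\cdot N}{w\cdot N}w$, and the normal by $N'=\mathsf Kq''$. Here the second fundamental form $\mathsf K$ is nonnegative. The tangent vector becomes
\[
\big(\mathsf Rq',\ \mathsf Rw'-2(w\cdot N')N-2(w\cdot N)N'\big).
\]
Thus $|q'|$ is unchanged, and $\mathcal Q$ increases by $2|w\cdot N|\,\mathsf Kq''\cdot q''\ge0$.

Now let $Y=(Y_i)$ satisfy $\|D\Xi\,Y\|\le1$. Evolve each $Y_i$, $i<n$, for one step, and let $\mathcal E$ be the sum over the steps of $\int_0^\tau|w'(t)|^2dt$. At the junction of two steps $\mathcal Q$ changes by $O(1+\|Y\|)$. Also $|\mathcal Q(Y_0)|,|\mathcal Q(Y_n)|\le\|Y\|$, since $|q_0'|,|q_n'|\le1$. Summing the increments of $\mathcal Q$ gives
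\[
\mathcal E\le Cn(1+\|Y\|).
\]
On the other hand $|q_i'|\le n+1+\sqrt{n\tau\mathcal E}$. Each step starts with a free flight of duration at least $\tau^2/(R+1)$, so $|w_i'|^2\le C\tau^{-2}\mathcal E$ for $i<n$. Finally $|Y_n|\le\tau^{-C}|Y_{n-1}|+1$. Hence $\|Y\|\le\tau^{-C}(1+\sqrt{\mathcal E})$. Together the two bounds prove \eqref{eq.inverse}.

\smallskip
\noindent\textbf{The change of variables.} Fix $C\ge5$ so that \eqref{eq.inverse} holds and $\|D^2\Xi\|\le\tau^{-C}$. On the ball of radius $\tau^{3C}$ about a good orbit $X$, the map $\Xi$ is injective and $\|(D\Xi)^{-1}\|\le2\tau^{-C}$. The image contains the ball of radius $\tau^{5C}$ about $\Xi(X)$.

Let $\hat\xi$ have the entry $\xi$ in the slot of the step ending at time $s$, and zeros elsewhere. For large $K_0$ the map $\Psi=\Xi^{-1}(\Xi+\hat\xi)$ is defined near $X$, and
\begin{equation}\label{eq.close}
\|\Psi X-X\|\le2\tau^{K_0-C},\qquad
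\det D\Psi(X)=\frac{\det D\Xi(X)}{\det D\Xi(\Psi X)}=1+O(n\tau^{K_0-3C})=1+O(\tau).
\end{equation}
The sequence $\Psi X$ is an orbit which is displaced by $\xi$ at time $s$. Denote its initial state by $\psi(X_0)$.

The coordinates $\big(X_0,(X_{i+1}-\Phi_\tau X_i)_i\big)$ are triangular and have Jacobian one. In these coordinates $\Psi$ acts on the second group of variables by a translation. Therefore
\[
\det D\psi=\det D\Psi=1+O(\tau).
\]
The map $\psi$ is injective on good orbits. Indeed, if $\psi(X_0)=\psi(\tilde X_0)$, then $\Psi X=\Psi\tilde X$. So $\Xi(X)=\Xi(\tilde X)$ and $\|X-\tilde X\|\le4\tau^{K_0-C}$, which forces $X=\tilde X$.

The image of $\psi$ lies in $\{|w|\le R+1+\tau\}$. By comparison of volumes, it covers this set up to measure $O(\tau^{1/4})$. By \eqref{eq.close}, the integrand with displacement at $\psi(X_0)$ differs by $O(\tau)$ from the integrand without displacement at $X_0$. Changing variables by $\psi$ completes the proof.
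\end{proof}

\subsection{Visits of one ball to a corner}

Let $\varphi_t$ be the billiard flow of one cell $Q$. Let $T$ be its billiard map and $\mu$ the invariant probability measure of $T$ induced by Lebesgue measure. We use two known facts.
\begin{itemize}
\item[(B1)] At unit speed, the number of reflections in a unit of time is bounded \cite{Ch,CM}. Free flights are bounded too, since $Q$ is compact.
\item[(B2)] There are $C$ and $\lambda<1$ such that, for Lipschitz functions $f_1,f_2$,
\[
\Big|\int f_1\cdot f_2\circ T^n\,d\mu-\int f_1\,d\mu\int f_2\,d\mu\Big|\le C\lambda^n\|f_1\|_{\rm Lip}\|f_2\|_{\rm Lip}.
\]
\end{itemize}
Chernov \cite{Ch} proved (B2) under an additional hypothesis on the singularities. De Simoi and T\'oth \cite{DT} removed that hypothesis for dispersing tables with bounded horizon and corners but no cusps.

Put $t_*=(\log\delta)^2$. Speeds are restricted to a fixed interval $[\sigma,1/\sigma]$. Let $Z$ be the set of states within distance $C_1\delta$ of a corner, where $C_1$ is fixed.

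Any line makes an angle bounded away from zero with at least one of the two arcs at a corner. So each state in $Z$ has a reflection within time $O(\delta)$, either forward or backward. This reflection belongs to the set $U$ of reflections within $C_2\delta$ of a corner, for a suitable $C_2$. The function $1_U$ has a majorant with integral $O(\delta)$ and Lipschitz norm $O(1/\delta)$.

\begin{lemma}\label{lem.pairs}
We have $\int_0^{2L}m(Z\cap\varphi_{-t}Z)\,dt\lesssim\delta^3(L\delta+t_*)$.
\end{lemma}

\begin{proof}
By (B1) and the preceding observation, the integral is $\lesssim\delta^2\sum_{|n|\le CL}\mu(U\cap T^{-n}U)$. The terms with $|n|\le t_*$ are $O(\delta)$. The others are $O(\delta^2)$ by (B2).
\end{proof}

For the next two lemmas fix a corner $o$ with wedge $V$. Let $a\ge0$ be smooth, with compact support in $\operatorname{int}V\times(\R^2\setminus\{0\})$. Put
\[
A(q,v)=a\big((q-o)/\delta,v\big),\qquad
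\bar a(r)=\frac1{2\pi|Q|}\int_V\int_0^{2\pi}a(y,r\cos\vartheta,r\sin\vartheta)\,d\vartheta\,dy .
\]

\begin{lemma}\label{lem.lln}
We have $\big\|\int_0^LA\circ\varphi_t\,dt-L\delta^2\bar a(|v|)\big\|_1=o(L\delta^2)$.
\end{lemma}

\begin{proof}
By dominated convergence we may fix the speed. Using a partition of unity and time reversal, we may assume that $N\cdot v\le-c<0$ on the support of $a$, for one inward normal $N$ of $V$. Then every state in the support of $A$ has its next reflection within time $C\delta$.

Let $f$ assign to a reflection the integral of $A$ over the flight which ends there. For a reflection at $q$ with incoming velocity $v$ we have
\[
f=\int_0^{C\delta}A(q-tv,v)\,dt .
\]
To see this, note that the support of $A$ is at distance at least $c\delta$ from both arcs. A segment of length $O(\delta)$ starting there can therefore meet an arc only transversally. After doing so it stays outside $Q$, so it cannot end at $q$.

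It follows that $f=O(\delta)$, that $f$ has Lipschitz norm $O(1)$, and that its support has measure $O(\delta)$. Let $n$ be of order $L$. By (B2), the variance of $\sum_{i<n}f\circ T^i$ is $O(L\delta^3t_*)$, which is $o((L\delta^2)^2)$. The mean of the sum is $n\bar\tau\delta^2\bar a$, where $\bar\tau$ is the mean free time.

By the ergodic theorem the number of reflections up to time $L$ is almost surely $(1+o(1))L/\bar\tau$. Since $f\ge0$, we can bound the time integral between sums with $n=(1\pm\varepsilon)L/\bar\tau$, outside a set of small measure. Hence $(L\delta^2)^{-1}\int_0^LA\circ\varphi_t\,dt$ tends to $\bar a$ in probability. This variable is nonnegative and has mean $\bar a$, so it converges in $L^1$.
\end{proof}

The next lemma says that the times of the visits cannot be predicted from the initial state, if that state is known only to polynomial accuracy. Let $J_b$ be the factor of $J$ belonging to the ball, and put $A_t=(A\circ\varphi_t)*J_b$.

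\begin{lemma}\label{lem.square}
We have $\int_0^L\int A_t^2\,dm\,dt\lesssim t_*L\delta^3$.
\end{lemma}

\begin{proof}
For every $t$ we have $\int A_t^2\,dm\lesssim\delta^2$. This suffices for $t\le t_*$. For $t>t_*$ write
\[
\int A_t^2\,dm=\int F\cdot A\circ\varphi_t\,dm,\qquad F=A_t*J_b .
\]
Here $0\le F\lesssim1$ and $\int F\,dm\lesssim\delta^2$. The Lipschitz constants of $F$ and $A$ are bounded by a power of $1/\delta$, independently of $t$. Apply Proposition \ref{prop.shadow} in $Q$, with $s=t-t_*$, $r=t_*$, and $\tau\le\delta^{40}$ a sufficiently high power of $\delta$. For a mollifier $J'$ of radius $\tau^{K_0}$ we get
\[
\int A_t^2\,dm=\int F\cdot P\circ\varphi_{t-t_*}\,dm+O(\delta^{10}),\qquad P=(A\circ\varphi_{t_*})*J' .
\]
It remains to show that $P\lesssim t_*\delta$ outside a set of measure $O(\delta^{10})$.

The lines tangent to an arc or passing through a corner form finitely many curves of finite length in the space of oriented lines. Discard the states whose line is within $\delta^{10}$ of these curves, and those within $\delta^{10}$ of $\partial Q$. They have measure $O(\delta^{10})$.

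Let $x$ be any other state with $P(x)\ne0$, so that its speed is of order one. On the support of $J'(\cdot-x)$ the next reflection is a smooth injective function of the oriented line. The map from reflections to lines has bounded derivative, and locally takes $\mu$ to a constant multiple of the invariant measure on lines. Hence the law of the next reflection under $J'(\cdot-x)$ has a density $f$ with respect to $\mu$, and $\|f\|_{\rm Lip}\le\delta^{-C}$.

If an orbit is in the support of $A$ at time $t_*$, then by (B1) its $n$th reflection lies in $U$ for some $n\in[ct_*,Ct_*]$. So by (B2),
\[
P(x)\lesssim\sum_{ct_*\le n\le Ct_*}\int f\cdot1_U\circ T^n\,d\mu\lesssim t_*\big(\delta+\delta^{-C-1}\lambda^{ct_*}\big)\lesssim t_*\delta .\qedhere
\]
\end{proof}

\subsection{Checking condition C}

We first rule out returns which do not belong to the same passage through a corner.

\begin{lemma}\label{lem.return}
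For every $\sigma>0$ the following holds if $K$ is large enough. Consider the states on the contact faces, incoming or outgoing, with all speeds in $[\sigma,1/\sigma]$. Those whose free orbit meets a contact face at a time in $(K\delta,L]$ have flux $o(\delta^2)$. The same holds backward in time.
\end{lemma}

\begin{proof}
Let the first face belong to the bodies $b,p$ and the second to $b',p'$. The flux is bounded by a multiple of Lebesgue measure in all coordinates except $z_p$, with ball $b$ restricted to $Z$. A meeting at time $t$ implies that, throughout $[t,t+\delta]$, ball $b'$ is in $Z$ and piston $p'$ is within $C\delta$ of an end. So it suffices to bound the measure of this event at a given time $t$, integrate over $K\delta\le t\le2L$, and divide by $\delta$.

Fix the states of all the balls. We claim that the condition on $p'$ has measure $O(\delta)$. If $p'\ne p$, this follows from invariance of Lebesgue measure. Suppose $p'=p$, so that the piston starts within $\delta$ of an end. If $K$ is large and $c$ is small, it is not within $C\delta$ of either end for $K\delta\le t\le c$. For $t\ge c$, unfold its motion to a rotation of a circle. The unfolded position is an affine function of the speed with slope $t$. It lies in a given arc of length $O(\delta)$ for a set of speeds of measure $O(\delta(1+t)/t)=O(\delta)$. This proves the claim.

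The condition on the balls has time integral $O(L\delta^4)$ if $b'\ne b$. If $b'=b$, Lemma \ref{lem.pairs} applies. So the flux is $O(\delta^3(L\delta+t_*))=o(\delta^2)$. Time reversal gives the last assertion.
\end{proof}

Choose $R$ so that $g$ vanishes at total energy above $R$. Then so do $G$ and $h_g$, and we consider only energies at most $R$. By Lemma \ref{lem.corner} there is a compact set $\GG\subset\Omega^*\cap\Omega_R$ with
\begin{equation}\label{eq.most}
\int_{\GG}n\,d\nu\ge\nu(\Omega_R)-\varepsilon .
\end{equation}
Take $\chi\in C_c(\Omega^*)$ with $0\le\chi\le1$ and $\chi=1$ on $\GG$. Let $\GG_1$ be its support and put $h=\chi h_g$. Then $h$ is continuous, and $\|h-h_g\|_{L^1(\nu)}\le2\varepsilon\|g\|_\infty$.

Choose $\sigma$ so that all speeds along the corner orbits of states in $\GG_1$ lie in $[2\sigma,1/(2\sigma)]$. Choose $K$ as in Lemma \ref{lem.return}, and so large that all reflections of these orbits occur at rescaled times in $(-K,K)$.

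The rescaled walls converge smoothly to those of the corner billiard on bounded sets, and the reflections in question are transversal. So, uniformly on $\GG_1$ and for $|t|\le2K\delta$, the ball and piston taken alone have the same sequence of reflections as the corner orbit. Their final energies are those of $E^+$, up to $o(1)$. In particular they have no contact during $[-2K\delta,0)$, and so they move freely then. We deduce:
\begin{equation}\label{eq.nodouble}
\text{a crossing in $\GG_1$ has no crossing of the same link in the preceding time $K\delta$.}
\end{equation}

Say that a contact of the true flow at time $t$ \emph{starts an isolated cluster} if its state $\omega$ is in $\GG$ and the following hold.
\begin{enumerate}
\item[(i)] All other balls are farther than $\sqrt\delta$ from the corners of their cells.
\item[(ii)] The only contacts in $[t-L,t+L]$ are the $n(\omega)$ contacts given by the corner orbit.
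\item[(iii)] The free continuation of the orbit has no crossing in $(t+K\delta,t+L]$.
\end{enumerate}
Failure of (i) has rate $O(\delta^3)$. Under (i), no other link has a contact or crossing within time $2K\delta$. So if (ii) fails, there is a free flight of the system, of duration in $(K\delta,L]$, which joins another contact to the first or last contact of the cluster. By Lemma \ref{lem.return}, failure of (ii) or (iii) has rate $o(\delta^2)$. It now follows from \eqref{eq.flux} and \eqref{eq.most} that, for small $\delta$, the contacts outside isolated clusters have rate at most $2\varepsilon\delta^2$.

Let $\mathcal B$ be the set of initial states which have such a contact in $[0,L]$, or any contact within $K\delta$ of the times $0$ and $L$. Then $m(\mathcal B)\le3\varepsilon L\delta^2$. We distinguish three cases.

\smallskip
\noindent\textbf{Case $x\in D_\delta\times\R^d$, $x\notin\mathcal B$.} If there is no contact in the window, then $G=H_h=0$. Otherwise the window contains exactly one complete isolated cluster, with first state $\omega$. Then $G=h(\omega)+o(1)$. Also $H_h=h(\omega)$, by (i), (iii) and \eqref{eq.nodouble}. These states have measure $O(L\delta^2)$, so they contribute $o(L\delta^2)$ to $\|G-H_h\|_1$.

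\smallskip
\noindent\textbf{Case $x\in\mathcal B$.} Let $\mathcal N$ be the number of crossings in $\GG_1$ during the window. We have $|G|+|H_h|\le4\|g\|_\infty(1+(\mathcal N-1)_+)$. The integral of $(\mathcal N-1)_+$ is at most $L$ times the rate of crossings in $\GG_1$ which are followed by another within time $L$. This rate is $o(\delta^2)$. For gaps above $K\delta$ use Lemma \ref{lem.return}. For smaller gaps, \eqref{eq.nodouble} shows that the links differ, so (i) fails. Thus the contribution is at most $(12\varepsilon\|g\|_\infty+o(1))L\delta^2$.

\smallskip
\noindent\textbf{Case $x\notin D_\delta\times\R^d$.} Here $G=0$. By (B1) we have $H_h=O(L)$, and the relevant states have measure $O(\delta^3)$. The contribution is $O(L\delta^3)$.

\smallskip
Since $\varepsilon$ is arbitrary, Condition C holds.

\subsection{Checking condition A}

We may assume that $h$ is supported on one link, with bodies $b,p$. We first replace the sum over crossings by a time integral. Let $\eta$ be a continuous probability density supported in a small interval about $0$. Define
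\[
\Theta(y+sv,\ e\cdot y+su,\ v,u,E')=\eta(s)\,h(y,v,u,E'),
\]
and $\Theta=0$ elsewhere, where $E'$ denotes the other energies. On the support of $h$ the quantity $e\cdot v-u$ is bounded below. So if the interval is small, $\Theta$ is continuous, and has compact support in the set where $y\in\operatorname{int}V$, $\zeta>-1$, $v\ne0$ and $u\ne0$.

For any such function let $I_\Theta$ be $\delta^{-1}$ times its integral along the free orbit during $[0,L]$. Let $\bar\Theta(E)$ be $(|Q_b|\ell_p)^{-1}\iint\Theta\,dy\,d\zeta$, averaged over the direction of $v$ and the sign of $u$. For the function just defined, $\bar\Theta=\bar h$, since the Jacobian of the parametrization is $e\cdot v-u$. Moreover $\|H_h-I_\Theta\|_1=O(\delta^3)$, since the two differ only through crossings within $O(\delta)$ of the ends of the window. It therefore suffices to prove
\begin{equation}\label{eq.goal}
\|I_\Theta*J-L\delta^2\,\bar\Theta\circ E\|_1=o(L\delta^2).
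\end{equation}

For functions supported in a fixed compact set, both terms in \eqref{eq.goal} have norm $O(L\delta^2\|\Theta\|_\infty)$. By uniform approximation and linearity we may thus assume that
\[
\Theta=a(y,v)\,a_1(\zeta,u)\,a_2(E'),
\]
with smooth compactly supported factors and $a\ge0$.

Unfold the piston to the rotation $\alpha\mapsto\alpha+rt$ of a circle of length $2\ell$, where $\ell=\ell_p+2\delta$ and $r=|u|$. Then $a_1(z^j/\delta,u)$ becomes a smooth bump of width $O(\delta)$ in $\alpha$. Its Fourier series is
\[
\sum_{l\in\mathbb Z}\beta_l(r)\,e^{i\pi l\alpha/\ell},\qquad
|\beta_l(r)|\lesssim\frac{\delta}{1+\delta|l|},\qquad
\beta_0(r)=\frac\delta{2\ell}\sum_\pm\int a_1(\zeta,\pm r)\,d\zeta .
\]

The term $l=0$ contributes $\delta^{-1}\beta_0\,a_2\int_0^LA\circ\varphi_t\,dt$ to $I_\Theta$. By Lemma \ref{lem.lln}, this is $L\delta^2\bar\Theta\circ E+o(L\delta^2)$ in $L^1$. Convolution with $J$ changes it by $o(L\delta^2)$.

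Let $I'$ be the contribution of the terms $l\ne0$. Since $J$ is a product, $\|I'*J\|_1\le\|I'*J_b\|_1$, where the last convolution acts on the variables of the ball only. We have
\[
I'*J_b=\delta^{-1}a_2\sum_{l\ne0}\beta_l(r)\,e^{i\pi l\alpha/\ell}\int_0^LA_t\,e^{i\pi lrt/\ell}\,dt .
\]
Apply Parseval's identity in the phase $\alpha$, and then Plancherel's theorem in the speed $r$. This gives
\[
\iint|I'*J_b|^2\,d\alpha\,dr\lesssim\sum_{l\ne0}\frac1{|l|(1+\delta|l|)^2}\int_0^LA_t^2\,dt\lesssim|\log\delta|\int_0^LA_t^2\,dt .
\]
The function $I'*J_b$ is supported in a set of bounded measure. By the Cauchy--Schwarz inequality and Lemma \ref{lem.square},
\[
\|I'*J\|_1\lesssim\big(|\log\delta|^3L\delta^3\big)^{1/2}=\delta^{3/4}|\log\delta|^{3/2}=o(L\delta^2).
\]
This proves \eqref{eq.goal}, and hence Condition A.

\subsection{Proof of Lemma \ref{lem.corner} and Theorem \ref{thm.index}}

\begin{proof}[Proof of Lemma \ref{lem.corner}]
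As for any billiard in a polyhedron, almost every orbit is defined for all times, avoids the edges, and has finitely many reflections in each bounded time interval. Its velocities are images of the initial one under countably many linear isometries. So almost surely none is parallel to a face.

Take $y_0$ in the interior of $V$. The vector $(y_0,1)$ points strictly into each of the four half-spaces which define the polyhedron. Hence its inner product with the velocity, in the kinetic energy metric, increases strictly at each reflection. The return map to the contact face preserves the finite measure $\nu|_{\Omega_R}$ where it is defined. By Poincar\'e recurrence, the states which return infinitely often form a null set. After the last contact the piston reflects at most once, and the ball reflects finitely often in the wedge. The same holds backward in time. So almost every state is regular.

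The final velocity of a regular orbit points strictly into all four half-spaces, and so does the reverse of its initial velocity. These conditions, and the finitely many transversal reflections in between, persist under small perturbations. This proves openness and local constancy.

Every regular state is the $i$th return of a unique leading state $\omega$, with $0\le i<n(\omega)$. Since returns preserve $\nu$, we obtain \eqref{eq.kac}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.index}]
\textbf{Case $-e\in V$.} Both inward normals $N$ of $V$ satisfy $e\cdot N\le0$. A reflection of the ball adds a positive multiple of $N$ to $v$, and a reflection of the piston increases $u$. So neither increases $e\cdot v-u$. This quantity is negative just after a contact, so no further contact occurs. Thus every regular state is leading and $n=1$.

If $M_p=1$, a contact exchanges $e\cdot v$ and $u$. For a uniformly distributed direction, $v_1=e\cdot v$ has density $\pi^{-1}(2E_b-v_1^2)^{-1/2}$. The sum of $\frac12(v_1-u)_+$ over the signs of $v_1$ and $u$ is $\max(|v_1|,|u|)$. The substitution $s=v_1^2/2$ gives the stated rate.

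\textbf{Case $-e\notin V$.} One side of $V$ has an inward normal $N$ with $e\cdot N>0$. Take $v$ with $N\cdot v>0$, and let $v^-$ be its reflection in that side. Then $e\cdot v^-<e\cdot v$, and we choose $u$ strictly between these numbers. Let $y\in\Delta_j$ be close to an interior point of the corresponding side of $\Delta_j$.

Follow this contact state backward in time. The gap $\zeta-e\cdot y$ opens until the ball meets the side, which takes a short time. It then closes at the rate $u-e\cdot v^->0$. If $y$ is close enough to the side, the gap vanishes before any other reflection. So there is a nonempty open set of states which are not leading, and $\theta_j<1$.
\end{proof}

\section{Discussion: towards prescribed energies and large networks}\label{sec.discussion}

The absolute continuity of the initial law is used through domination by Lebesgue measure. In particular it lets us average over the speed of a piston, in Lemma \ref{lem.return} and in the proof of Condition A. To start from exactly prescribed energies, one would have to exclude a resonance between the visits of the ball and one specified period of the piston. That is a question about the billiard flow, and our estimates for the map do not answer it.

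We have stated the convergence in terms of finite-dimensional distributions. For a tilted piston the energies pass through intermediate values during a cluster, over a time which vanishes in the limit. A statement in the usual Skorokhod topology would have to merge each cluster into one jump.

Finally, the number of bodies is fixed throughout. Theorem \ref{thm.main} carries out the first step of the programme of \cite{GG} for finite ball--piston networks. It gives no estimates uniform in the size of the network, and does not address the hydrodynamic limit. Theorem \ref{thm.index} shows that for tilted pistons the second step should start from the cluster generator $\LL$.

\end{document}
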